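\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}}

\begin{document}
\title{Geodesic necks for the evolution of minimal tori in analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ding-Li-Liu flow of maps from flat tori when the torus degenerates at infinite time. For every closed real-analytic target we prove their conjecture that the limit consists of bubbles joined by a closed cycle of geodesic segments. No assumption is made on the bubbles or on the tension field. We also find the rate of degeneration and a length formula. The main tool is a one-sided gradient inequality on degenerating tori, valid through arbitrary bubble trees.
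\end{abstract}
\maketitle

\section{Introduction}

Let $(N,h)$ be a closed Riemannian manifold. Up to diffeomorphism, the flat metrics of unit area on $T^2=\R^2/\mathbb Z^2$ are
\[
g_{a,b}=b^{-1}\big((dx^1+a\,dx^2)^2+b^2(dx^2)^2\big),\qquad a\in\R,\ b>0.
\]
A nonconstant critical point of $E(u,g)=\frac12\int|du|_g^2\,dv_g$ in both $u:T^2\to N$ and $g=g_{a,b}$ is a branched minimal torus. To find such points, Ding-Li-Liu \cite{DLL} introduced the gradient flow
\begin{equation}\label{flow}
\partial_tu=\tau(u,g),\qquad \dot a=-b^2\partial_aE,\qquad \dot b=-b^2\partial_bE,
\end{equation}
where $\tau(u,g)$ is the tension field. It is the genus one case of the Teichm\"uller harmonic map flow \cite{RT}. By \cite{DLL}, solutions exist globally and are smooth for large $t$, and the energy $E(t)$ decreases to a limit $E_\infty$.

Let $\rho$ be the length of the shortest closed geodesic of $g$. If $\rho(t)$ stays away from zero, the flow subconverges, modulo diffeomorphisms, to a minimal torus or a point, together with bubbles. In the degenerate case, Ding-Li-Liu showed that if no bubble forms then the image subconverges to a point or a closed geodesic. They conjectured \cite[Remark 4.2]{DLL} that in general the limit away from the bubbles is a point or a closed geodesic, or at least a closed cycle of geodesic segments.

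For harmonic maps from degenerating surfaces, necks converge to geodesics, possibly of infinite length \cite{CT,Zhu,CLW}. For approximate harmonic maps they can be arbitrary curves \cite{HRT}. Rupflin \cite{R1} proved that on tori the condition $\|\tau\|_{L^2}=o(\rho^2)$ gives geodesics and is sharp. Li-Liu-Zhu \cite{LLZ} obtained length formulas under related decay conditions, and so partially confirmed the conjecture. For the flow itself such conditions have been verified only in the absence of bubbles. Here we prove the conjecture for all analytic targets.

We need some notation. When $\rho<1$, a change of coordinates in $SL(2,\mathbb Z)$, which preserves \eqref{flow}, makes the $x^1$-circles shortest. Then $b=\rho^{-2}$, and $(T^2,4\pi^2b\,g)$ is the cylinder $P=[0,2\pi b]\times S^1$ with coordinates $(s,\theta)$, $s=2\pi bx^2$, and with its ends identified by a rotation. Put
\[
\phi=|u_s|^2-|u_\theta|^2-2i\,u_s\cdot u_\theta,\qquad \Phi=\int_P\phi\,ds\,d\theta,\qquad D=\|\tau(u,g)\|_{L^2(T^2,g)} .
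\]

\begin{defn}
A sequence $(u_k,g_k)$ with $\rho_k\to0$ \emph{converges to a closed geodesic cycle} if there are cyclically ordered points $s_k^1,\dots,s_k^p\in\R/2\pi b_k\mathbb Z$, with mutual distances tending to infinity, such that:
\begin{itemize}
\item[(1)] each $u_k(\cdot+s_k^i,\cdot)$ converges on $\R\times S^1$ to a nontrivial finite bubble tree of harmonic spheres without necks, and the energies of all these spheres add up to $\lim E(u_k)$;
\item[(2)] there are geodesics $\gamma_i:[0,1]\to N$, possibly constant, joining consecutive trees, with
\[
\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup_{s_k^i+R\le s\le s_k^{i+1}-R}\Big|u_k(s,\theta)-\gamma_i\Big(\frac{s-s_k^i}{s_k^{i+1}-s_k^i}\Big)\Big|=0 .
\]
\end{itemize}
If $p=0$ we ask instead that $E(u_k)\to0$ and that $u_k$ converge uniformly to a point or a closed geodesic $\gamma_1(x^2)$. We write $\lambda_i$ for the length of $\gamma_i$ and $\vartheta_i=\lim(s_k^{i+1}-s_k^i)/2\pi b_k$, with $\vartheta_1=1$ if $p\le1$.
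\end{defn}

\begin{thm}\label{main1}
Let $(N,h)$ be closed and real-analytic, and let $(u,g)$ solve \eqref{flow} with $\liminf_{t\to\infty}\rho(t)=0$. Then there are $t_k\to\infty$ with $\rho(t_k)\to0$ such that $(u(t_k),g(t_k))$ converges to a closed geodesic cycle.
\end{thm}

When the torus degenerates along all times, we can say more.

\begin{thm}\label{main2}
Let $(N,h)$ be closed and real-analytic, and let $(u,g)$ solve \eqref{flow} with $\rho(t)\to0$.
\begin{itemize}
\item[(1)] The following limits exist, are finite and agree:
\[
e_\infty:=\lim_{t\to\infty}\frac{E(t)-E_\infty}{\rho(t)^2}=\lim_{t\to\infty}\frac1{t\rho(t)^2}.
\]
\item[(2)] There is a set of times of asymptotic density one along which $D=o(\rho^2)$ and $\Phi=(2e_\infty+o(1))\rho^2$. Every sequence $t_k\to\infty$ in this set has a subsequence converging to a closed geodesic cycle.
\item[(3)] In each such limit, $\lambda_i=0$ whenever $\vartheta_i=0$, and
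\[
\sum_{\vartheta_i>0}\frac{\lambda_i^2}{\vartheta_i}=2e_\infty .
\]
In particular the total length is at most $\sqrt{2e_\infty}$, and it is positive exactly when $e_\infty>0$.
\item[(4)] For every sequence $t_k\to\infty$, a subsequence of $u(t_k)$ converges in $L^2(T^2)$ to a map of $x^2$ alone that is a geodesic outside finitely many points.
\end{itemize}
\end{thm}

\begin{rem}
The bubbles may be branched or degenerate and may form at any number of scales. Analyticity is used in an essential way, and we make no claim for targets that are only smooth.
\end{rem}

Both theorems rest on the following inequality.

\begin{thm}\label{main3}
Let $(N,h)$ be closed and real-analytic. For $k$ in an infinite set of positive integers, let $u_k$ be smooth maps from flat tori of unit area to $N$, with $D_k+|\Phi_k|+\rho_k^2\le2^{-k}$ and $E(u_k)\to E_*<\infty$. Then
\[
\sum_k2^k\Big(E(u_k)-E_*-\tfrac12\re\Phi_k\Big)_+<\infty .
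\]
\end{thm}

There are two difficulties. First, the necks carry energy of order $\rho^2$, so a tiny excess of energy in the bubbles could keep dragging them. To rule this out we need an inequality of \L ojasiewicz type at an arbitrary bubble tree. Simon's inequality \cite{Si} gives convergence of the flow when there is no singularity \cite{KRT}, and versions near a single bubble are known \cite{R2,RWW}. Yin's notes \cite{Yin} prove finiteness of energies near a tree with one neck, using the Phragm\'en-Lindel\"of principle, Weierstrass preparation and a cylindrical decomposition. We use the same three tools. However, we must treat several necks of unrelated lengths $L_j$, on which the energy depends through series in $e^{-L_j}$ and $L_je^{-L_j}$ that need not converge. We do so by induction on the number of necks. The argument also draws on Ilyashenko's quasianalyticity method \cite{Il}, its extension to several variables in the case without logarithms \cite{KRS}, the elimination method of Denef-van den Dries \cite{DvdD}, and Kurdyka's gradient inequality \cite{Ku}.

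Second, a neck that is long, but short compared with the torus, can pull on the bubbles with a force much larger than $\rho^2$. We cannot treat this force as an error. We show instead that the work it does has a favorable sign. This is why Theorem \ref{main3} is one-sided.

Section \ref{s2} collects energy estimates on cylinders. Section \ref{s3} proves the finiteness theorem. In Section \ref{s4} we expand harmonic maps on necks and prove Theorem \ref{main3}. Section \ref{s5} treats the flow and proves Theorems \ref{main1} and \ref{main2}.

\section{Energy estimates on cylinders}\label{s2}

In this section we decompose a degenerating sequence and estimate it on the necks.

Embed $N$ isometrically and analytically in $\R^d$ \cite{Na}, and let $\pi_N$ be the nearest point projection. Extend $h$ to a tubular neighborhood by $\pi_N^*h+|d(y-\pi_Ny)|^2$. The extension is analytic and $N$ is totally geodesic for it. If $\Gamma$ denotes its Christoffel symbols, the tension field on $P$ is $\tau=\Delta u+\Gamma(u)(\nabla u,\nabla u)$.

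Let $u=u_k$ have bounded energy and satisfy $D+|\Phi|+1/b\le\delta$, where $\delta=\delta_k\to0$. We usually drop the index $k$. By scaling,
\begin{equation}\label{tens}
\|\tau\|_{L^2(P)}\le D/\sqrt b\le\delta^{3/2},\qquad \|\tau\|_{L^1(P)}\le D .
\end{equation}

\begin{lem}\label{hopf}
For every interval $I$ with $|I|\ge1$,
\[
\int_{I\times S^1}|\phi|\le C|I|\big(|\Phi|/b+D/\sqrt b\big)\le C|I|\delta^{3/2}.
\]
\end{lem}
\begin{proof}
We have $(\partial_s+i\partial_\theta)\phi=2\tau\cdot(u_s-iu_\theta)$, so $\|\bar\partial\phi\|_{L^1}\le CD/\sqrt b$. The circle mean $\bar\phi(s)$ has average $\Phi/4\pi^2b$ and oscillation at most $C\|\bar\partial\phi\|_{L^1}$. On functions with zero circle means, $\bar\partial^{-1}$ has an integrable kernel. Hence $\|\phi-\bar\phi\|_{L^1}\le C\|\bar\partial\phi\|_{L^1}$.
\end{proof}

We use the standard bubble decomposition \cite{DT,Pa,HRT}. Along a subsequence there are finitely many \emph{vertices} of two kinds. A cylindrical vertex is a chart $(s-s_k^i,\theta)$ in which a nontrivial bubble tree appears. A plane vertex is a chart $c_k+r_kz$, $r_k\to0$, attached to a parent vertex. In the chart of the parent, the children have scales tending to zero and centers converging to distinct points. In each chart $u_k$ converges in $H^2_{loc}$, away from these points, to a possibly constant harmonic map. We place the rotation identifying the ends of $P$ in the middle of the longest gap between the $s_k^i$, so that no other rotation occurs.

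The vertices are joined by \emph{necks}. Cylindrical necks lie between consecutive $s_k^i$. Plane necks are annuli centered at $c_k$, between a plane vertex and its parent. Each neck has conformal coordinates $(\sigma,\theta)$, and its length tends to infinity. The energy on each $Z_\sigma=[\sigma-1,\sigma+1]\times S^1$ in a neck is below the small-energy threshold. Let $d(\sigma)$ be the distance to the ends of the neck and $\bar u(\sigma)$ the circle mean. If there is no bubble, $P$ is a single neck and $d=\infty$.

\begin{lem}\label{decay}
For $d(\sigma)\ge3$ we have $\|\nabla u\|_{H^1(Z_\sigma)}\le Ce^{-d/2}$ on plane necks, and $\|\nabla u\|_{H^1(Z_\sigma)}\le C(e^{-d/2}+\delta^{3/4})$ on cylindrical necks.
\end{lem}
\begin{proof}
With $\tau$ computed in the neck coordinates, the standard estimates \cite[Lemmas 2.1, 2.2]{R1} are
\begin{equation}\label{ang}
\int_{\{\sigma\}\times S^1}|u_\theta|^2\le Ce^{-d(\sigma)}+C\int|\tau|^2e^{-|\sigma-\sigma'|}d\sigma'd\theta
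\end{equation}
and $\|\nabla u\|_{H^1(Z_\sigma)}\le C(\|\nabla u\|_{L^2}+\|\tau\|_{L^2})$, the last norms taken on a slightly longer cylinder. On a cylindrical neck, combine them with Lemma \ref{hopf}. On a plane neck, the circle $\{\sigma\}\times S^1$ bounds a disc of radius $r\le Ce^{-d}$ in $P$. The last term of \eqref{ang} is then at most $Cr\delta^3$. The Pohozaev identity on the disc gives $|\int(|u_\sigma|^2-|u_\theta|^2)d\theta|\le Cr\delta^{3/2}$, and the claim follows.
\end{proof}

Fix $R\ge3$. Along a subsequence, the length of each neck divided by $\log(1/\delta)$ has a limit in $[0,\infty]$. The neck is \emph{long} if this limit is infinite and \emph{short} otherwise. The \emph{core} of a long neck is the set $\{d\ge R+4\log(1/\delta)\}$. Let $\cS$ be the complement of the cores.

\begin{lem}\label{cores}
\begin{itemize}
\item[(1)] On each core $\|\nabla^2u\|_{L^2(Z_\sigma)}\le C\delta^{3/2}$. On plane cores also $|\bar u'|\le C\delta^{3/2}$.
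\item[(2)] We have $\int_{P\setminus\cS}|\nabla u|^2=\re\Phi+O(\delta^{7/5})$. Hence $E(u)-\frac12\re\Phi=E(u;\cS)+O(\delta^{7/5})$.
\item[(3)] On a cylindrical core of length $\ell$, let $Q$ be the increment of $\bar u$. Then
\[
|Q|^2\le C\delta\ell,\qquad |\bar u'-Q/\ell|\le C\delta,\qquad \int|\bar u''+\Gamma(\bar u)(\bar u',\bar u')|\le C(D+\delta^{7/4}).
\]
\end{itemize}
\end{lem}
\begin{proof}
The claims on plane cores follow from Lemma \ref{decay}, which also bounds their energy by $C\delta^3$. On cylindrical cores \eqref{ang} gives $\int|u_\theta|^2\le C\delta^3$. Apply elliptic estimates to $u-\bar u$, and note that $\bar u''$ is the circle mean of $\Delta u$. With the norms on the right taken on a slightly longer cylinder, we get
\begin{equation}\label{hess}
\|\nabla^2u\|_{L^2(Z_\sigma)}\le C\big(\|u_\theta\|_{L^2}+\|\tau\|_{L^2}+\|\nabla u\|_{L^4}^2\big).
\end{equation}
This proves (1). The complement of the cylindrical cores has length $O(\log(1/\delta))$, so (2) follows from Lemma \ref{hopf}.

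By (2) the cores have energy $O(\delta)$. This bounds $|Q|^2/\ell$ and, with \eqref{tens}, gives $\int|\bar u''|\le C\delta$. Summing the squares of \eqref{hess} and using the Poincar\'e inequality on circles gives $\|\nabla(u-\bar u)\|_{L^2}\le C\delta^{5/4}$ on the core. Also $|u-\bar u|\le C\delta^{3/2}$ there. Averaging the equation over circles now gives the last inequality.
\end{proof}

\section{Asymptotic expansions and a finiteness theorem}\label{s3}

In this section we study the finite-dimensional functions that will describe the energy near a bubble tree. The aim is Proposition \ref{sum}. The letter $t$ does not denote time here.

\begin{defn}
Let $U$ be a set with functions $t:U\to\{\re t\ge0\}$ and $H:U\to[2,\infty)$. We call $H$ the \emph{height}. A map $f$ from $U$ to a Banach space has the \emph{expansion} $f\sim\sum c_\gamma e^{-\gamma t}$ if the $c_\gamma$ are maps on $U$, only finitely many of the real exponents $\gamma$ lie below any bound, and for some $K$ and all integers $J\ge1$,
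\begin{equation}\label{exp}
\sum_{\gamma<J}\|c_\gamma\|\le(JH)^{KJ},\qquad \Big\|f-\sum_{\gamma<J}c_\gamma e^{-\gamma t}\Big\|\le(JH)^{KJ}e^{-J\re t}.
\end{equation}
\end{defn}

Expansions can be added, multiplied, and multiplied by $e^{\gamma t}$. A domain in $\mathbb C$ is \emph{wide} if it contains a half-strip $\{\re t>t_R,\ |\im t|<R\}$ for every $R$.

\begin{lem}\label{comp}
\begin{itemize}
\item[(1)] Let $f$ have an expansion with positive exponents. For $w\in U$, let $\Psi_w$ be a holomorphic map between Banach spaces, bounded by $H^K$ on the ball of radius $H^{-K}$. Then for some $K'$, on the set $\{H^{K'}\le e^{\re t}\}$, the map $\Psi_w(f(w))$ has the expansion obtained by formal substitution.
\item[(2)] Let $U$ be a wide domain with coordinate $t$, and let $\log H=o(\re t)$ on each half-strip. A holomorphic function on $U$ with zero expansion vanishes.
\end{itemize}
\end{lem}
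\begin{proof}
(1) The exponents are bounded below by a positive number. So for $\varrho=(JH)^{-K_1}$, with $K_1$ large and independent of $J$, we have $\sum_{\gamma<J}\|c_\gamma\|\varrho^\gamma\le H^{-K}/10$. Substitute this finite sum into the Taylor series of $\Psi_w$. By Cauchy's estimates the resulting coefficients satisfy $\sum\|d_\gamma\|\varrho^\gamma\le2H^K$. Those with $\gamma<J$ do not depend on $J$, and they satisfy the first bound in \eqref{exp}. If $e^{-\re t}\le\varrho$, the second bound follows from this estimate of the tail and the Lipschitz bound $CH^{2K}$ for $\Psi_w$. If $e^{-\re t}>\varrho$, both terms of the difference are at most $2H^K(e^{-\re t}/\varrho)^J$.

(2) Take $J=\lfloor e^{\re t/4K}\rfloor$ in \eqref{exp}. Then $|f|\le\exp(-e^{\re t/4K})$ far out on each half-strip. On a half-strip with $R>2\pi K$, the Phragm\'en-Lindel\"of principle gives $f=0$.
\end{proof}

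A \emph{regular field} is a real closed field $\cH\supset\R$ of analytic germs at $t=+\infty$, closed under $d/dt$, with the following property. Each $f\in\cH\setminus\{0\}$ extends holomorphically to a wide domain, and for some real $\gamma$ we have $f(t+s)/f(t)\to e^{\gamma s}$ as $t\to+\infty$, locally uniformly in $s\in\mathbb C$. The field is \emph{slow} if always $\gamma=0$; then $\log|f|=o(\re t)$ on half-strips. Elements of a regular field are eventually monotone. The convergent Puiseux series in $e^{-t}$ form a regular field.

\begin{lem}\label{fields}
\begin{itemize}
\item[(1)] Let $\cH$ be regular in the variable $t'$, and let $t\in\cH$ satisfy $t/t'\to+\infty$. Then $\cH$ is a slow regular field in the variable $t$.
\item[(2)] Let $\cH$ be slow. Consider the real germs that are holomorphic on a wide domain and have there an expansion with holomorphic coefficients in $\cH$ and height $2+\sum|f_i|$, for finitely many $f_i\in\cH$. They form a regular field $\widehat\cH$, on which the leading exponent is a valuation.
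\end{itemize}
\end{lem}
\begin{proof}
(1) The derivative $\dot t=dt/dt'$ tends to infinity, and $(t(t'+s)-t(t'))/\dot t(t')\to\int_0^se^{\gamma\sigma}d\sigma$. So the inverse function is holomorphic on discs of radius $c\dot t\to\infty$. A bounded complex shift of $t$ changes $t'$ by $o(1)$.

(2) By Lemma \ref{comp}(2), a nonzero element has a leading term $c\,e^{-\gamma t}$, to which it is asymptotic on half-strips. By Lemma \ref{comp}(1), $\widehat\cH$ is closed under convergent power series in elements of positive valuation. In particular it is a field. It is henselian, because if $a_0$ has positive valuation and the other $a_i$ nonnegative valuation, then $a_0+X+a_2X^2+\dots+a_lX^l$ has a root $-a_0Y$, with $Y$ a convergent series in the $a_ia_0^{i-1}$. The residue field $\cH$ is real closed and the value group is $\R$, so $\widehat\cH$ is real closed. Cauchy's estimate gives closure under $d/dt$.
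\end{proof}

A \emph{Dulac map} is a holomorphic map $W(L)$ from a sector $\{|\arg L|<\epsilon,\ |L|>1/\epsilon\}$ to the complexification of a real Banach space, real for real $L$, which has an expansion with $t=L$, height $|L|$, positive exponents, and coefficients that are real polynomials in $L$. Derivatives and direct sums of Dulac maps are Dulac maps.

The \emph{corner} of $\R^n\times\R^m$ is the ideal point $x=0$, $L_1=\dots=L_m=+\infty$. Let $\cA_m$ be the algebra of germs at the corner of polynomials in $L$ with coefficients of the form
\begin{equation}\label{form}
\Psi\big(x,W_1(L_1),\dots,W_m(L_m)\big),
\end{equation}
where the $W_j$ are Dulac maps and $\Psi$ is real-analytic near the origin of the product Banach space. The number $n$ is arbitrary. The algebra is closed under differentiation and contains $e^{-cL_j}$ for $c>0$.

A \emph{regular arc} is an analytic map $(0,1)\to\R^{n+m}$ that tends to the corner at $0$, along which, for a suitable parameter $t\to\infty$, all functions of $\cA_m$ lie in one regular field. We require $t\le2\max L_j$ if $m\ge1$, and that the field consist of Puiseux series in $e^{-t}$ if $m=0$. A \emph{piece} is the image of an analytic map from an open cube whose restrictions to all lines in the first direction are regular arcs.

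To avoid repeated subsequences we work in an arbitrary ultrapower ${}^*\R$. A set contains a point if its ultrapower does. For an infinite number $B$, a number is \emph{$B$-flat} if its modulus is less than $B^{-j}$ for all $j\in\mathbb N$.

\begin{thm}\label{tame}
Let $z=(x,L)\in{}^*\R^{n+m}$ be infinitely close to the corner.
\begin{itemize}
\item[(a)] For finitely many functions in $\cA_m$, there is a piece containing $z$ on which each has constant sign.
\item[(b)] Let $B$ be infinite and $B\ge e^{L_j}$ for all $j$. There is $z^0$, with $z-z^0$ $B$-flat, at which every $f\in\cA_m$ is either zero or not $B$-flat.
\item[(c)] If $f_1,f_2,\ldots\in\cA_m$ are analytic on a common neighborhood of the corner, then near the corner finitely many of them define the common zero set of all.
\end{itemize}
\end{thm}

Neighborhoods of the corner are given by sign conditions. By compactness of the space of ultrafilters, (a) therefore implies that a set defined by sign conditions is covered near the corner by finitely many pieces contained in it.

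\begin{proof}
\step{1:} \emph{(a) implies (c).} By the dimension of a set we mean the least $d$ such that countably many analytic submanifolds of dimension at most $d$ cover it. Let $X_j$ be the zero set of $f_1,\dots,f_j$, and $X_\infty=\bigcap X_j$. Choose $j$ and a neighborhood minimizing the dimension $d$ of $X_j\setminus X_\infty$ in that neighborhood, and suppose this set is nonempty. Cover $X_j$ near the corner by finitely many pieces inside it.

Let $\psi$ parametrize one of them that is not contained in $X_\infty$, and choose $i$ with $f_i\circ\psi\not\equiv0$. A dense open set is mapped into $X_j\setminus X_\infty$, so $\psi$ has rank at most $d$. On each stratum of $\{f_i\circ\psi=0\}$ the rank is less than $d$, since otherwise $f_i\circ\psi$ would vanish on an open set by the constant rank theorem. Adding these finitely many $f_i$ thus lowers $d$, a contradiction.

\step{2:} \emph{The case $m=0$.} Apply the analytic cell decomposition for globally subanalytic sets \cite{vdDM} to the graph of $|x|$, with $|x|$ as first coordinate. The cell containing $z$ is the origin or is parametrized by a cube whose lines are subanalytic arcs tending to the origin. These are given by Puiseux series, which proves (a).

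For (b), the germs that are $B$-flat at $z$ form a finitely generated ideal. By \L ojasiewicz's distance inequality \cite{BM}, its generators have a common zero $z^0$ at $B$-flat distance from $z$. A germ that is $B$-flat at $z^0$ is $B$-flat at $z$, so it vanishes at $z^0$.

\step{3:} \emph{Separating the largest variable.} Now let $m\ge1$ and assume the theorem for all smaller $m$. Say $t=L_m$ is the largest $L_j$, and let $\gamma_j$ be the standard part of $L_j/t$. For $j<m$ write
\[
L_j=\gamma_jt+c_j+x_j'\qquad\text{or}\qquad L_j=\gamma_jt\pm L_j',
\]
with $c_j\in\R$, $x_j'$ infinitesimal and $L_j'$ positive infinite. Put $x_0=1/t$ and $x_0'=x_0\sum L_j'$; both are infinitesimal. Then $z=\pi(w)$, where $w=(x,x_0,x_0',x',L')$ has $m'<m$ large variables. Let
\[
H=t\exp\sum L_j'.
\]
Apply (b) to $w$ with $B=H(w)$. We obtain $w^*$ at which every $c\in\cA_{m'}$ is zero or lies in modulus between two powers of $H$, and $z=\pi(w^*)+y^*$ with $y^*$ $H$-flat. The relation $x_0'=x_0\sum L_j'$ still holds at $w^*$.

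An \emph{admissible domain} $U$ is a set of complex $w$ given by conditions of the following form. The small variables have modulus less than $\epsilon$. The numbers $t$ and $L_j'$ lie in $\{|\arg|<\epsilon,\ |\cdot|>1/\epsilon\}$, and $\sum|L_j'|<\epsilon|t|$. Finally, $|c|>|H|^{-K}$ for finitely many $c\in\cA_{m'}$ that satisfy $|c|>H^{1-K}$ at $w^*$. Decreasing $\epsilon$ gives $|H|^{K'}\le e^{\re t}$ for any prescribed $K'$.

Call a piece in the $w$-space \emph{fine} if it contains $w^*$ and satisfies a sufficiently long finite list of sign conditions that hold at $w^*$. The list will be enlarged finitely many times. Fine pieces exist by (a), and they lie in $U$. On their arcs $t/t'\to\infty$, where $t'$ is the parameter of the arc: this follows from $x_0'\to0$ if $m'\ge1$, and is clear if $m'=0$. By Lemma \ref{fields}(1), each arc has a slow field $\cH$ in the parameter $t$. Hence it extends to a wide domain with values in $U$, and $\log|H|=o(\re t)$ on half-strips.

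Let $\cR_\nu$ be the ring of holomorphic functions $f(w,y)$ on some set $\{w\in U,\ y\in\mathbb C^\nu,\ |y_i|<|H|^{-K}\}$, real at real points, with the following properties. In the supremum norm in $y$, $f$ has an expansion $\sum_{\gamma\ge0}c_\gamma(w,y)e^{-\gamma t}$ with height $|H|$ and holomorphic coefficients. The Taylor coefficients $c_{\gamma,\alpha}(w)$ of $c_\gamma$ at $y=0$ have the form $c/\Delta^j$. Here $\Delta\in\cA_{m'}$ is fixed with $\Delta(w^*)\ne0$, and the numerators $c\in\cA_{m'}$ are analytic on one neighborhood of the corner. We pass freely to smaller domains.

If $f\in\cA_m$, then $f(\pi(w)+y)\in\cR_{n+m}$, with $\Delta=1/H$. Indeed, if $\gamma_j>0$, the expansion of $W_j$ becomes an expansion in $t$ with positive exponents, because $|e^{\pm L_j'}|\le|H|$. Now apply Lemma \ref{comp}(1) to $\Psi$, with the $W_j$ for which $\gamma_j=0$ regarded as parameters.

\step{4:} \emph{Preparation.} Call $f\in\cR_\nu$ \emph{null} if all $c_{\gamma,\alpha}(w^*)=0$. We claim that a null function vanishes over every fine piece, and in particular over $w^*$. By (c), all $c_{\gamma,\alpha}$ vanish on a fine piece. Along each arc and for $|\hat y_i|<1$, the function $f(w(t),H^{-K-1}\hat y)$ has zero expansion. It vanishes for large $t$ by Lemma \ref{comp}(2), and on the whole arc by analyticity. This proves the claim.

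Suppose $f$ is not null. Let $\gamma$ be least such that some $c_{\gamma,\alpha}(w^*)\ne0$, and let $l$ be the least such $|\alpha|$. After a real linear change of $y$, which can be chosen for finitely many $f$ at once, the coefficient $c$ of $y_\nu^l$ in $c_\gamma$ is nonzero at $w^*$. Write $y=(y',y_\nu)$. Up to a null function,
\[
f=c\,e^{-\gamma t}(y_\nu^l+f_1),\qquad f_1\in\cR_\nu,
\]
where the coefficient of exponent $0$ in $f_1$ is $O(|y'|+|y_\nu|^{l+1})$.

Rescale $y_\nu=H^{-K_1}\hat y_\nu$ and $y'=H^{-K_2}\hat y'$, with $K_2\gg K_1\gg K$. On a smaller $U$, the function $\hat f_1=H^{K_1l}f_1$ has norm less than $1/10$ in the Banach algebra of absolutely convergent series on the unit polydisc. In that algebra Weierstrass division by $\hat y_\nu^l+\hat f_1$ is given by a Neumann series, which is holomorphic in $\hat f_1$. By Lemma \ref{comp}(1), quotient and remainder have expansions. Their Taylor coefficients are given by formal division, so they are polynomials in those of the data. Thus division holds in $\cR_\nu$, and up to a null function
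\begin{equation}\label{prep}
f=c\,e^{-\gamma t}\,f_2\,P_f .
\end{equation}
Here $f_2$ is a unit close to $1$, and $P_f\in\cR_{\nu-1}[y_\nu]$ is monic of degree $l$. Its other coefficients are $O(|H|^K(|y'|+|e^{-\gamma't}|))$ for some $K$ and some $\gamma'>0$. For $\nu=0$ we have \eqref{prep} with $P_f=1$.

\step{5:} \emph{Proof of (a).} We prove the following by induction on $\nu$. Given an $H$-flat $y^*$, finitely many $f\in\cR_\nu$ and a number $K$, there is an analytic map $(w,y)$ from a cube such that:
\begin{itemize}
\item its image contains $(w^*,y^*)$, and on it $|y_i|<H^{-K}$ and each $f$ has constant sign;
\item $w$ parametrizes a fine piece;
\item along each line in the first direction, the $y_i$ lie in $\widehat\cH$ and have positive valuation.
\end{itemize}
By Lemma \ref{comp}(1), the last property implies that every function of $\cR_\nu$ defined along the line lies in $\widehat\cH$. For $\nu=0$ the assertion follows from Step 4.

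For $\nu>0$, replace the non-null functions by their polynomials $P_f$, and add $y_\nu$ to the list. By cylindrical algebraic decomposition \cite[Section 2.3]{BCR}, there are finitely many polynomials in the coefficients with the following property. Over a connected set on which their signs are constant, the real roots of the list are continuous functions $\xi_1<\dots<\xi_q$, of constant multiplicity in each member. Apply the induction hypothesis to these polynomials, with $K$ increased so that $|\xi_i|<H^{-K}$ for the original $K$. On the resulting cube the roots are analytic. Along each line they lie in the real closed field $\widehat\cH$, and they have positive valuation because the coefficients do.

If $y_\nu^*$ lies on a root, take the graph of that root. Otherwise it lies between a root $\xi$ and an adjacent root or endpoint $\xi'=\pm H^{-K}$. We parametrize this band by
\[
y_\nu=\xi+(\xi'-\xi)\frac{\theta e^{-t}}{1-\theta+\theta e^{-t}},\qquad 0<\theta<1 .
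\]
For fixed $\theta$ this has positive valuation, and the induction is complete. For $\nu=n+m$, the map $\pi(w)+y$ is the piece required in (a).

\step{6:} \emph{Proof of (b).} We show by induction on $\nu$ that there is $y^0$, with $y^0-y^*$ $B$-flat, such that each $f\in\cR_\nu$ is zero or not $B$-flat at $(w^*,y^0)$. All values at $w^*$ and all Lipschitz constants in $y$ are bounded by powers of $B$.

If no non-null function is $B$-flat at $(w^*,y^*)$, take $y^0=y^*$. By Step 4 this covers $\nu=0$. Otherwise some $P_f$ is $B$-flat there. Choose $y'^0$ by induction. Let $\Bbbk\subset{}^*\R$ be the real closure of the field generated by the values of $\cR_{\nu-1}$ at $(w^*,y'^0)$. It has no nonzero $B$-flat element. Since $P_f(w^*,y'^0,y_\nu^*)$ is $B$-flat, $y_\nu^*$ is at $B$-flat distance from a root $y_\nu^0\in\Bbbk[i]$. The imaginary part of this root is $B$-flat, hence zero. Division by $P_f$ shows that every function of $\cR_\nu$ has its value at $(w^*,y^0)$ in $\Bbbk$. Finally take $z^0=\pi(w^*)+y^0$.
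\end{proof}

\begin{cor}\label{finite}
Let functions \eqref{form} be analytic on a neighborhood of $\{|x|\le r,\ L_j\ge L_0\}$, including its points at infinity. A subset of this region defined by sign conditions on polynomials in $L$, in these functions and in their derivatives has finitely many connected components.
\end{cor}
\begin{proof}
At each point of the compact space $\{|x|\le r\}\times[L_0,\infty]^m$ the germs lie in some $\cA_{m'}$, the finite $L_j$ being treated as small variables after translation. Pieces are connected.
\end{proof}

\begin{prop}\label{sum}
Let $f$ and $Y_1,\dots,Y_q\ge0$ have the form \eqref{form}, with $f\to0$ at the corner. Fix $c>0$ and use the coordinates $v=(x,e^{-cL_1},\dots,e^{-cL_m})$. Suppose that points $v_k\to0$ and numbers $0\le\kappa_{i,k}\to0$ satisfy, with $\delta=2^{-k}$ and a constant $A$,
\begin{equation}\label{hyp}
\Big|\nabla_vf+\sum_i\kappa_i\nabla_vY_i\Big|\le A\delta,\qquad \kappa_iY_i\le A\delta,\qquad L_j\le A\log(1/\delta).
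\end{equation}
Then $\sum_k2^kf(v_k)_+<\infty$.
\end{prop}
\begin{proof}
Write $\kappa_i=\xi_i^2$ and regard $\xi$ and $\delta$ as further small variables. Fix a large integer $A'$ and a small $r$. Let $\Omega$ be the set of $(v,\xi,\delta)$, $0<\delta<r$, where $f$ and the functions
\[
1-\frac{|v|^2+|\xi|^2}{r^2},\qquad 1-\frac{|\nabla_vf+\sum\kappa_i\nabla_vY_i|^2}{(A'\delta)^2},\qquad 1-\frac{\kappa_iY_i}{A'\delta},\qquad 1-\delta^{A'}e^{cL_j}
\]
are all positive. At the given points the displayed functions exceed $1/2$ for large $k$.

Consider an arc in $\Omega$ along which $\delta\to0$ and all $v_j$ and $Y_i$ are monotone. Then $d\mu=\sum|dv_j|+\sum|dY_i|$ is a finite measure. On a tail of the arc, in the direction of travel,
\begin{equation}\label{work}
-df\le\sum\kappa_i\,dY_i+C\delta|dv|\le C\delta\,d\mu .
\end{equation}
Indeed, a nonincreasing $Y_i$ contributes with the right sign. Any other $Y_i$ is bounded below on a tail, and then $\kappa_i\le C\delta$.

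We claim that $f^2<\delta$ on $\Omega$ if $r$ is small. Otherwise Theorem \ref{tame} gives a regular arc in $\Omega\cap\{\delta\le f^2\}$. On it $f\to0$, whereas \eqref{work} gives $d(1/f)\le C\,d\mu$, a contradiction.

Let $\Theta$ be the product of $f$ and the displayed functions. By Sard's theorem there is a linear form $l(v,\xi)$ such that
\[
\mathcal C=\{(v,\xi,\delta)\in\Omega:\ d_{v,\xi}(\log\Theta+l)=0\}
\]
is a smooth curve. The derivatives of $v_j,\xi_i,\delta,Y_i$ along $\mathcal C$ have the signs of Jacobian determinants. After clearing denominators, Corollary \ref{finite} shows that $\mathcal C$ is a finite union of points and of arcs on which these functions are monotone.

If $k$ is large and $f(v_k)>0$, then $\Theta e^l$ attains its maximum on the slice $\delta=2^{-k}$ of $\Omega$. The maximum point lies on one of the finitely many arcs with $\inf\delta=0$, and there $f\ge c'f(v_k)$ with $c'>0$ independent of $k$. Parametrize such an arc by $\delta$. Since $f^2<\delta$, \eqref{work} gives $f(\delta)\le C\int_0^\delta\delta'\,d\mu(\delta')$. Hence, summing over large $k$,
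\[
\sum_k2^kf(2^{-k})\le C\int\delta'\sum_{2^k\le1/\delta'}2^k\,d\mu(\delta')\le2C\int d\mu<\infty .\qedhere
\]
\end{proof}

\section{Refined neck analysis: the gradient inequality}\label{s4}

In this section we show that small harmonic necks depend on their length through Dulac maps. We then prove Theorem \ref{main3}.

On $[-L,L]\times S^1$ put $\partial_\pm=\frac12(\partial_\sigma\mp i\partial_\theta)$ and consider
\begin{equation}\label{neck}
\partial_+\partial_-w=\mathcal Q(w)(\partial_+w,\partial_-w).
\end{equation}
Here $\mathcal Q(w)$ is a real symmetric bilinear map depending analytically on $w$ near $0$. The \emph{collars} are the cylinders of length $2$ at the two ends. We allow complex $L$ with $|\arg L|<1/10$. Then $\sigma$ runs along the polygon through $-L,-L+2,L-2,L$, and $|\sigma-\sigma'|$ below means $\pm(\sigma-\sigma')$ with nonnegative real part.

Fix $\beta$ with $1/\beta$ an integer at least $4$. Put $\varepsilon=e^{-\beta L}$ and $\omega=e^{-\beta(\re L-|\re\sigma|)}$. With suprema over subcylinders $Z$ of unit length, define
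\[
\|w\|_\cE=\sup|w|+\sup_Z\|\omega^{-1}\partial_\pm w\|_{L^8(Z)},\qquad \|F\|_*=\sup_Z\|\omega^{-1}F\|_{L^2(Z)} .
\]
A right inverse $G$ of $\partial_+\partial_-$ is given on Fourier modes by
\[
(GF)_n=-\frac2{|n|}\int_{-L}^Le^{-|n||\sigma-\sigma'|}F_n\,d\sigma'\quad(n\ne0),\qquad (GF)_0=4\int_0^\sigma(\sigma-\sigma')F_0\,d\sigma' .
\]
For \emph{data} $\mathbf a=(a^+,a^-,q,p)$, with norm $\sum|n||a_n^\pm|+|q|+|p|$, put
\[
\alpha=q+p\,\varepsilon\sigma+\sum_{n\ne0}\big(a_n^+e^{|n|(\sigma-L)}+a_n^-e^{-|n|(\sigma+L)}\big)e^{in\theta}.
\]
Any $u\in H^2$ equals $\alpha+G\partial_+\partial_-u$, with
\begin{equation}\label{data}
a_n^\pm=\tfrac12\big(u_n\pm u_n'/|n|\big)(\pm L),\qquad q=\bar u(0),\qquad p=\bar u'(0)/\varepsilon,
\end{equation}
although these $a^\pm$ need only lie in $H^{3/2}(S^1)$.

\begin{lem}\label{dulac}
For $\mathbf a$ in a small ball and $|L|$ large, the equation
\begin{equation}\label{fix}
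w=\alpha+G\mathcal Q(w)(\partial_+w,\partial_-w)
\end{equation}
has a unique small solution in $\cE$, and it is holomorphic in $(\mathbf a,L)$. If a small $u\in\cE$ solves \eqref{fix} up to an error, then $\|u-w\|_\cE$ is at most $C$ times the $\cE$-norm of the error. Moreover
\[
L\longmapsto\big(\mathbf a\mapsto w|_{\rm collars}\big)
\]
is a constant plus a Dulac map, with values in the space of bounded holomorphic maps from the ball to $W^{1,8}$.
\end{lem}

\begin{proof}
\step{1:} \emph{Existence.} On nonzero modes, the kernels of $\partial_\pm G$ are geometric series. They are bounded by $Ce^{-|\re(\sigma-\sigma')|}(1+1/\mathrm{dist})$, and that of $G$ obeys a similar bound with a logarithmic singularity. Young's inequality, and direct integration for the zero mode, give $\|GF\|_\cE\le C\|F\|_*$ uniformly in $L$. The nonlinearity is holomorphic and quadratically small from $\cE$ to $\|\cdot\|_*$. The contraction principle gives the first two assertions. For holomorphy in $L$ we identify nearby polygons by piecewise affine maps.

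\step{2:} \emph{Formal solutions.} Fix an integer $J\ge2$ and consider monomials
\[
\mathfrak m=\varepsilon^\mu\,e^{-(|j_+|+|j_-|)L}\,e^{(j_++j_-)\sigma+i(j_+-j_-)\theta}\,\sigma^lL^{l'},\qquad j_\pm\in\mathbb Z,\quad \mu,l,l'\in\mathbb N_0 .
\]
We call $\mu$ the \emph{order}. For $S\subset\{+,-\}$ let $d_S=l+l'+\#\{\iota\in S:j_\iota=0\}$. Let $\cB_S$ be the space of series in the monomials with $d_S\le\mu$, with the $\ell^1$ norm that gives $\mathfrak m$ the weight $J^{d_S-\mu}$.

In a product, any cancellation among the indices $j_+$, or among the $j_-$, raises the order by at least $2/\beta$. So $\cB_\emptyset$ is a Banach algebra, and multiplication $\cB_\emptyset\times\cB_+\times\cB_-\to\cB_{+-}$ has norm at most $1$. To see the latter, note that if the product has $j_+=0$, then either the second factor has $j_+=0$ or a cancellation has occurred; similarly for $j_-$. Also $\alpha\in\cB_\emptyset$ and $\partial_\pm\alpha\in\cB_\pm$, with norms at most $C\|\mathbf a\|$.

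We claim that if $F\in\cB_{+-}$ has only terms of order less than $J$, then
\begin{equation}\label{formal}
\|GF\|_{\cB_\emptyset}+\|\partial_+GF\|_{\cB_+}+\|\partial_-GF\|_{\cB_-}\le C\|F\|_{\cB_{+-}},
\end{equation}
with $C$ independent of $J$, and that $G$ does not lower the order.

Let $F$ be a monomial. On its polynomial factor, $\partial_\pm$ acts as $j_\pm+\frac12\partial_\sigma$. Since $l<J$, the operator $\frac12\partial_\sigma$ has norm at most $1/2$. So for $j\ne0$ the inverse of $j+\frac12\partial_\sigma$ has norm at most $2$ and does not raise the degree. For $j=0$ we use $2\int_0^\sigma$, which raises the degree by one; this is paid for by the definition of $d_S$. Applying the two inverses, with an integration first if there is one, gives a particular solution $w^0$. The derivative $\partial_\pm w^0$ involves only the inverse belonging to $j_\mp$. Hence $w^0$ satisfies \eqref{formal}.

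It remains to estimate the harmonic function $GF-w^0$. Suppose $n=j_+-j_->0$. Then $GF$ is characterized by $\partial_+GF=0$ at $\sigma=L$ and $\partial_-GF=0$ at $\sigma=-L$. The correction is a combination of $e^{n(\sigma-L)+in\theta}$ and $e^{-n(\sigma+L)+in\theta}$, whose coefficients are, up to sign, $n^{-1}\partial_\pm w^0$ evaluated at $\pm L$. This evaluation does not lower the order or raise the degree, so \eqref{formal} holds. The case $n<0$ is symmetric. If $j_+=j_-\ne0$, the correction is $-w^0(0)-\sigma\partial_\sigma w^0(0)$. Its order has risen by at least $2/\beta$, which pays for the extra factor $\sigma$. If $j_+=j_-=0$ there is no correction. This proves the claim.

On a ball of data independent of $J$, the contraction principle now gives a small $F_J\in\cB_{+-}$, holomorphic in $\mathbf a$, such that
\[
F_J=\big[\mathcal Q(w_J)(\partial_+w_J,\partial_-w_J)\big]_{\mu<J},\qquad w_J=\alpha+GF_J .
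\]
Comparing Picard iterates shows that the terms of order less than $J$ do not change when $J$ is increased.

\step{3:} \emph{The remainder.} Suppose $J^2|L|^2|\varepsilon|\le1$. On the neck, a monomial divided by its weight is at most
\[
(J|\varepsilon L|)^\mu\,\omega^{(|j_+|+|j_-|)/\beta}.
\]
Monomials in $\cB_{+-}$ with $j_+=j_-=0$ have $\mu\ge2$, and $(J|\varepsilon L|)^2\le|\varepsilon|\le\omega$. So $\|F_J\|_*\le C\|F_J\|_{\cB_{+-}}$, and $w_J$ is small in $\cE$. The discarded terms have $\|\cdot\|_*$-norm at most $C|\varepsilon|^{-1}(J|\varepsilon L|)^J$. By Step 1, the same bound holds for $\|w-w_J\|_\cE$.

On a collar, a monomial becomes $\varepsilon^{\mu'}$, with $\mu'\ge\mu$, times a polynomial in $L$ of degree at most $\mu$. The total coefficient of $\varepsilon^{\mu'}$ in $w_J$ is bounded in $C^1$ by $C(CJ|L|)^{\mu'}$. It does not depend on $J$ for $\mu'<J$, nor on $L$ for $\mu'=0$. Summing the terms with $\mu'\ge J$ and renaming $J$ gives \eqref{exp}. If $J^2|L|^2|\varepsilon|>1$, the remainder bound in \eqref{exp} follows from the bounds on $w$ and the coefficients after increasing $K$.
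\end{proof}

We apply the lemma with $\mathcal Q=-\Gamma$, in coordinates centered at a point of $N$. We also add a component $w'$, with zero data, solving $\Delta w'=h(w)(\nabla w,\nabla w)$. By the divergence theorem with a cutoff on the collars, the energy of $w$ between the collars is then a holomorphic function of $(w,w')|_{\rm collars}$.

\begin{proof}[\textbf{Proof of Theorem \ref{main3}}]
Put $\delta=2^{-k}$ and suppose the series diverges. A sequence in a compact metric space has a convergent subsequence along which a given divergent positive series still diverges, by finite partitions and a diagonal argument. So all extractions in Section \ref{s2} and below can be made while keeping the divergence. If there is no bubble, then $E_*=0$, $\cS$ is empty, and Lemma \ref{cores}(2) already gives a contradiction. So assume there are bubbles.

\step{1:} \emph{The domain.} Let $\Sigma$ be the complement in $P$ of the sets $\{d>R+2\}$ in the necks. In the charts of the vertices, $\Sigma$ depends on $k$ only through the centers of the deleted discs. Pull back by diffeomorphisms that are translations near these discs and the adjacent collars. Then $\Sigma$ is a fixed surface with a metric $g_\zeta$ that is polynomial in the displacements $\zeta=\zeta_k\to0$ of the centers. Moreover $u_k\to v_\infty$ in $W^{1,8}(\Sigma)$, with $v_\infty$ harmonic.

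The surface $\cS$ is the union of $\Sigma$ and cylinders $Z_j=[-L_j,L_j]\times S^1$, $1\le j\le m$. Each short neck gives one cylinder, which overlaps $\Sigma$ in both collars. Each long neck gives two, and each of these overlaps $\Sigma$ in one collar and has one \emph{free end}. We have $L_j\to\infty$ and $L_j\le C\log(1/\delta)$.

Choose $\beta$, independently of $R$, so that $e^{\beta L_j}\le\delta^{-1/10}$ for large $k$. Center the coordinates for $Z_j$ at the limit of $\bar u(0)$. By Lemma \ref{decay}, $\|u\|_\cE\le Ce^{-R/2}+o(1)$ on $Z_j$, and the parameters $q,p$ of $u$ in \eqref{data} tend to zero. By interior regularity the data $a^\pm$ of $v_\infty$ have norm at most $Ce^{-R/2}$. Fix $R$ so large that Lemma \ref{dulac} applies. Let $W_j$ be the Dulac maps it provides.

\step{2:} \emph{A finite-dimensional family.} For $v$ near $v_\infty$ in $W^{1,8}(\Sigma)$, consider
\begin{equation}\label{lin}
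\Delta_{g_\zeta}y=-\Gamma(v)(\nabla v,\nabla v)_{g_\zeta}\quad\text{on }\Sigma .
\end{equation}
Let $\tilde v$ be the solution with the boundary values of $v$. It is $W^{2,4}$ in the interior. So the data $a^\pm$ of $\tilde v$, on the end circles of the $Z_j$ that lie inside $\Sigma$, satisfy $\sum|n||a_n^\pm|<\infty$. At free ends take zero data. Together with parameters $q_j,p_j$, these data determine solutions $w_j$ of \eqref{fix}. Let $\mathcal K(v)$ be the solution of \eqref{lin} equal to $w_j$ on $\partial\Sigma$.

The map $\mathcal K$ is analytic in $(v,\zeta,q,p,W_1,\dots,W_m)$ near $(v_\infty,0)$. Its derivative in $v$ is compact, because $W^{2,4}$ embeds compactly in $W^{1,8}$, and compactly in the space of data under the trace.

Now take $v=u$, with the parameters $\zeta,q,p,L$ of $u$. By \eqref{tens}, $\|\tilde u-u\|_{H^2}\le C\delta^{3/2}$. By Lemma \ref{cores}(1), the true data of $u$ at the free ends are $O(\delta^{3/2})$ in $H^{3/2}$. So the data we use differ from the true data by $O(\delta^{3/2})$ in $H^{3/2}$, and the corresponding harmonic functions differ by $O(\delta^{3/2})$ in $\cE$. Also $\|\tau\|_*\le Ce^{\beta L_j}\delta^{3/2}\le C\delta^{7/5}$. Lemma \ref{dulac} gives
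\[
\|u-w_j\|_\cE+\|u-\mathcal K(u)\|_{W^{1,8}}\le C\delta^{7/5}.
\]
In particular $\mathcal K(v_\infty)=v_\infty$ when the other arguments are zero.

Choose a real operator $\Pi$ of finite rank such that $1-D_v\mathcal K+\Pi$ is invertible at this point. By the implicit function theorem we can solve
\[
v-\mathcal K(v)+\Pi(v-v_\infty)=\xi\in\operatorname{range}\Pi .
\]
Put $x=(\xi,\zeta,q,p)$, and join $v$ to the $w_j$ by a fixed cutoff on the collars. This gives maps $U(x,L)$ on the surface $\cS$ with parameters $\zeta,L$. By construction,
\[
f(x,L)=E(U(x,L))
\]
has the form \eqref{form}, and so do the mean values of $U$ on the free ends. For the map $u$ take $\xi=\Pi(u-v_\infty)$. Then $(x,L)$ tends to the corner and
\begin{equation}\label{close}
\|U-u\|_{W^{1,8}(\Sigma)}+\sum_j\|U-u\|_{\cE}\le C\delta^{7/5}.
\end{equation}
By Lemma \ref{cores}(2),
\begin{equation}\label{value}
f(x,L)=E(u)-\tfrac12\re\Phi+O(\delta^{7/5}).
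\end{equation}
In particular $f\to E_*$ at the corner.

\step{3:} \emph{The first variation.} Let a dot denote the derivative in one of the variables $(x,L)$. By Cauchy's estimate, $\dot U$ is bounded in $W^{1,8}(\Sigma)$ and in $\cE$.

Varying $\zeta$ or $L_j$ also changes the metric. The resulting term in $\dot f$ is bounded by the $L^1$ norm of the Hopf differential of $U$ on $\Sigma$, or by its average along $Z_j$. By Lemma \ref{hopf}, conformal invariance and \eqref{close}, it is $O(\delta^{7/5})$.

The remaining term is $dE(U)[\dot U]=dE(u)[\dot U]+O(\delta^{7/5})$. Integrate by parts. Since $\cS$ lies in a part of $P$ of length $O(\log(1/\delta))$, we have $\|\tau\|_{L^1(\cS)}\le C\delta^{7/5}$. On a free end, Lemma \ref{cores}(1) allows us to replace $u$ by $\bar u$, and shows that the ends of plane cores are negligible.

For the $i$-th cylindrical core, let $\ell_i$ be its length. Let $q_i^\mp$ be the means of $U$ on its left and right ends, and put $Q_i=q_i^+-q_i^-$. By \eqref{close} and Lemma \ref{cores}(3), we have $|Q_i|^2\le C\delta\ell_i$, and $\bar u'=Q_i/\ell_i+O(\delta)$ at both ends. The two boundary terms therefore add up to
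\[
\frac{2\pi}{\ell_i}\Big(h(q_i^-)(Q_i,\dot q_i^-)-h(q_i^+)(Q_i,\dot q_i^+)\Big)+O(\delta|\dot q_i^\pm|)=-\kappa_i\dot Y_i+O(\delta|\dot q_i^\pm|),
\]
where $\kappa_i=\pi/\ell_i\to0$ and $Y_i=h(q_i^-)(Q_i,Q_i)\ge0$. Thus
\[
\Big|\dot f+\sum_i\kappa_i\dot Y_i\Big|\le C\delta\sum_i|\dot q_i^\pm|+C\delta^{7/5},\qquad \kappa_iY_i\le C\delta .
\]

The $x$-derivatives of $q_i^\pm$ are bounded, and their $L_j$-derivatives are $O(e^{-\beta L_j/2})$. Also $\delta^{7/5}\le\delta e^{-\beta L_j/2}$. Hence \eqref{hyp} holds for $f-E_*$, with $c=\beta/2$. Proposition \ref{sum} and \eqref{value} show that the series converges, a contradiction.
\end{proof}

\section{Evolution of minimal tori}\label{s5}

In this section we prove Theorems \ref{main1} and \ref{main2}. The first lemma is a finite-length version of the criterion in \cite{R1}.

\begin{lem}\label{good}
Suppose the energy is bounded, $b\to\infty$, $D=o(1/b)$ and $\Phi=O(1/b)$. Then a subsequence converges to a closed geodesic cycle. If $\vartheta_i=0$ then $\lambda_i=0$. If $\vartheta_i>0$, the corresponding core satisfies $b\int|\nabla u|^2\to\lambda_i^2/\vartheta_i$.
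\end{lem}
\begin{proof}
Use Section \ref{s2} with $\delta=C/b$. By Lemma \ref{decay}, the energy and oscillation of $u$ on $\{d\ge R\}$ are at most $Ce^{-R/2}+o(1)$ on plane necks, on short necks, and on the parts of long necks outside the cores. The cores have energy $O(1/b)$.

On a cylindrical core of length $\ell\le2\pi b$ we have $|u-\bar u|\to0$. Parametrize $\bar u$ affinely by $[0,1]$ and call the result $\gamma$. By Lemma \ref{cores},
\[
\int_0^1|\gamma'|^2\le C\ell/b,\qquad \int_0^1|\gamma''+\Gamma(\gamma)(\gamma',\gamma')|\le C\ell\,(D+\delta^{7/4})\to0 .
\]
So $\gamma$ is bounded in $W^{2,1}$, and it subconverges in $H^1$ to a geodesic in $N$. This geodesic is constant if $\ell=o(b)$, and closed if there is no bubble. Finally $\int|\nabla u|^2=\frac{2\pi}\ell\int_0^1|\gamma'|^2+O(\delta^{5/2})$, by the proof of Lemma \ref{cores}.
\end{proof}

For large $t$, and wherever $b=\rho^{-2}>1$, the flow satisfies
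\begin{equation}\label{ode}
\dot E=-D^2-\tfrac14|\Phi|^2,\qquad \dot b=\tfrac b2\re\Phi .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
For large $t$ the class of the shortest geodesic is constant, so we may use fixed coordinates. Put
\[
\epsilon=E-E_\infty,\quad X=\tfrac12\re\Phi,\quad V=\epsilon-X,\quad A^2=D^2+\tfrac14(\im\Phi)^2,\quad e=b\epsilon .
\]
The flow is not stationary, so $\epsilon>0$. By \eqref{ode},
\begin{equation}\label{ode2}
\dot\epsilon=-A^2-X^2,\qquad \dot b=bX,\qquad \dot e=b(VX-A^2).
\end{equation}
Let $\eta(\delta)$ be the supremum of $V_+$ over the large times at which $D+|\Phi|+1/b\le\delta$. Apply Theorem \ref{main3} at times that nearly attain $\eta(2^{-k})$; these times tend to infinity. As $\eta$ is nondecreasing, we get
\begin{equation}\label{eta}
\int_0^1\frac{\eta(\delta)}{\delta^2}\,d\delta<\infty,\qquad \eta(\delta)=o(\delta).
\end{equation}

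\step{1:} \emph{$e$ converges.} Call a time \emph{bad} if $VX>A^2/2$. At other times $\dot e\le0$. At a bad time $V$ and $X$ have the same sign and their sum is $\epsilon$. So both lie in $(0,\epsilon)$, and $A\le\epsilon$.

Fix $e_0>0$. At a late bad time with $e\ge e_0$ we have $D+|\Phi|+1/b\le C_0\epsilon$, where $C_0$ depends on $e_0$. Hence $V\le\eta(C_0\epsilon)\le\epsilon/2$ and $X\ge\epsilon/2$. It follows that
\begin{equation}\label{bad}
\frac{bVX}{e}\le\frac{2\eta(C_0\epsilon)}{\epsilon^2}X^2\le\frac{2\eta(C_0\epsilon)}{\epsilon^2}(-\dot\epsilon).
\end{equation}
The right side is integrable in $t$ by \eqref{eta}. So $\log\max(e,e_0)$ has finite positive variation for every $e_0>0$, and $e$ tends to a finite limit $e_\infty\ge0$.

\step{2:} \emph{The dissipation is small on average.} On the interval $I_t=[t,t+b(t)]$, $\log b$ varies by at most $\int_{I_t}|X|\le\sqrt{e(t)}\le C$. We claim that
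\begin{equation}\label{avg}
\frac1{b(t)}\int_{I_t}b^2(A^2+V^2)\,dt'\to0 .
\end{equation}
If $e_\infty=0$, this follows from $\int_t^\infty(A^2+X^2)=e(t)/b(t)$ and $bV=e-bX$.

Let $e_\infty>0$. By \eqref{ode2} and \eqref{bad},
\begin{equation}\label{int}
\int^\infty b\big(A^2+(VX)_-\big)\,dt<\infty .
\end{equation}
Since $V+X>0$, we have $V_-^2+X_-^2\le(VX)_-$. Now suppose $V>0$, so that $V$ and $|X|$ are at most $\epsilon+X_-$. If $A+X_-\ge1/b$, this gives $V\le C(A+X_-)$. Otherwise $D+|\Phi|\le C/b$, and $V\le\eta(C/b)=o(1/b)$. So \eqref{avg} follows from \eqref{int}.

Tile the time axis by consecutive intervals $I_t$. Since $\dot b=e-bV$, the mean of $\dot b$ over these intervals tends to $e_\infty$. Hence $b(t)/t\to e_\infty$, which proves (1). Also the mean of $b^2(A^2+V^2)$ up to time $t$ tends to zero. So $b(A+|V|)\to0$ along a set of density one. Together with Lemma \ref{good} this proves (2).

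For (4), use \eqref{avg} to choose $t_k'\in I_{t_k}$ with $b(A+|V|)\to0$. Then $\|u(t_k)-u(t_k')\|_{L^2}\le\int_{I_{t_k}}D\to0$, and Lemma \ref{good} applies at the times $t_k'$.

\step{3:} \emph{The length formula.} By Lemmas \ref{cores}(2) and \ref{good}, $\sum_{\vartheta_i>0}\lambda_i^2/\vartheta_i\le2e_\infty$. Equality holds if the necks with $\vartheta_i=0$ contribute $o(1/b)$ to $\Phi$. We may assume $e_\infty>0$, so that $b\sim e_\infty t$, and that there are bubbles.

Let $\mu_t$ be the image of the energy measure under $x^2:T^2\to\R/\mathbb Z$. Let $\chi$ be a function on $\R/\mathbb Z$ with $|\chi|\le1$ and $|\chi'|\le1$. Then $|\nabla\chi|_g\le b^{-1/2}$. Moreover $\dot g$ is trace-free with norm $O(|\Phi|)$. The local energy identity and Lemma \ref{hopf} give
\[
\Big|\frac d{dt}\int\chi\,d\mu_t\Big|\le D^2+\frac{CD}{\sqrt b}+C|\Phi|\int_P|\phi|\le C(D^2+|\Phi|^2)+C\sqrt b\,D\Big(\frac1b+|\Phi|\Big).
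\]
Integrate from $t$ to $\infty$, using \eqref{int} and $\int_t^\infty(b^{-2}+|\Phi|^2)\le C/t$. We find that $\mu_t$ has a limit $\mu_\infty$, and that $\int\chi\,d(\mu_t-\mu_\infty)=o(b^{-1/2})$.

By (2), $\mu_\infty$ has finite support. Take $\chi$ to be the distance to this support. Each bubble tree carries a definite amount of energy, so it lies within $o(b^{-1/2})$ of the support in $x^2$, that is, within $o(\sqrt b)$ in $s$. A neck with $\vartheta_i=0$ thus has length $o(\sqrt b)$. By Lemma \ref{hopf} it contributes $o(\sqrt b)\cdot O(b^{-3/2})=o(1/b)$ to $\Phi$. This proves (3).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
If $\rho(t)\to0$, apply Theorem \ref{main2}. Otherwise, for each large $B$ there are infinitely many disjoint time intervals on which $b=\rho^{-2}$ stays in $[B,2B]$ and runs from $B$ to $2B$. Their lengths are bounded below, because $|\dot b/b|\le E$. Since $D^2+|\Phi|^2$ is integrable, there are arbitrarily late times with $b\in[B,2B]$ and $D+|\Phi|\le B^{-2}$. Let $B\to\infty$ and apply Lemma \ref{good}.
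\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{CT} J. Chen and G. Tian, \emph{Compactification of moduli space of harmonic mappings}, Comment. Math. Helv. 74 (1999).
\bibitem{CLW} L. Chen, Y. Li and Y. Wang, \emph{The refined analysis on the convergence behavior of harmonic map sequence from cylinders}, J. Geom. Anal. 22 (2012).
\bibitem{DvdD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).
\bibitem{DLL} W. Ding, J. Li and Q. Liu, \emph{Evolution of minimal torus in Riemannian manifolds}, Invent. Math. 165 (2006), 225--242.
\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995), 543--554.
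\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{HRT} T. Huxol, M. Rupflin and P. Topping, \emph{Refined asymptotics of the Teichm\"uller harmonic map flow into general targets}, arXiv:1502.05791.
\bibitem{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, arXiv:math/0612745.
\bibitem{KRT} J. Kohout, M. Rupflin and P. Topping, \emph{Uniqueness and nonuniqueness of limits of Teichm\"uller harmonic map flow}, arXiv:1909.06422.
\bibitem{Ku} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{LLZ} J. Li, L. Liu and M. Zhu, \emph{Asymptotic analysis for approximate harmonic maps from degenerating cylinders and applications to minimal surfaces}, arXiv:2605.21202.
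\bibitem{Na} J. Nash, \emph{Analyticity of the solutions of implicit function problems with analytic data}, Ann. of Math. 84 (1966).
\bibitem{Pa} T. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).
\bibitem{R1} M. Rupflin, \emph{Convergence of almost harmonic maps to geodesic bubble trees}, arXiv:2210.13367.
\bibitem{R2} M. Rupflin, \emph{\L ojasiewicz inequalities for almost harmonic maps near simple bubble trees}, arXiv:2101.05527.
\bibitem{RT} M. Rupflin and P. Topping, \emph{Flowing maps to minimal surfaces}, arXiv:1205.6298.
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Yin} H. Yin, \emph{Local energy finiteness near a two-sphere bubble tree}, arXiv:2612.41946.
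\bibitem{Zhu} M. Zhu, \emph{Harmonic maps from degenerating Riemann surfaces}, Math. Z. 264 (2010).
\end{thebibliography}

\end{document}
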